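\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Real}{\operatorname{Re}}

\begin{document}

\title[Contraction semigroups on doubling spaces]{Contraction semigroups on doubling spaces have a bounded $H^\infty$-calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
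\subjclass[2020]{Primary 47A60; Secondary 47A12, 47D03, 46L52}
\keywords{Numerical range, spectral sets, $H^\infty$-calculus, noncommutative $L^p$-spaces, mixed norms, maximal regularity.}

\begin{abstract}
We prove that every contraction semigroup has a bounded $H^\infty$-calculus on a noncommutative $L^p$-space whose exponent is even or conjugate to an even one, and on every mixed-norm space $L^p(L^q)$, $1<p,q<\infty$. No positivity, matrix-level contractivity or dilation is assumed. Both results follow from a doubling property of the norm, under which any sector wider than the numerical range is a $K$-spectral set. The other noncommutative exponents are left open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction --- from the numerical range to a functional calculus}

The numerical range of a densely defined operator $A$ on a complex Banach space $X$ is
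\[
W(A):=\big\{x^*(Ax)\ :\ x\in\operatorname{dom}A,\ \|x\|=\|x^*\|=x^*(x)=1\big\}.
\]
Let $\Sigma_\omega:=\{z\neq0:|\arg z|<\omega\}$. For $0<\omega\le\pi/2$ we call $A$ \emph{$\omega$-accretive} if both operators $-e^{\pm i(\pi/2-\omega)}A$ generate $C_0$-semigroups of contractions. By the Lumer--Phillips theorem, this amounts to
\[
W(A)\subset\overline{\Sigma_\omega},\qquad I+A\ \text{ is onto}.
\]
The case $\omega=\pi/2$ says only that $T_s=e^{-sA}$ is a contraction semigroup.

Put $\chi(r):=\min\{r,1/r\}$. For $\omega<\theta<\pi$, let $H_0^\infty(\Sigma_\theta)$ consist of the holomorphic functions on $\Sigma_\theta$ that are $O(\chi(|z|)^a)$ for some $a>0$. They act on $A$ by
\begin{equation}\label{eq:cauchy}
\varphi(A)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\varphi(w)(w-A)^{-1}\rd w,\qquad \omega<\nu<\theta .
\end{equation}
The operator $A$ has a \emph{bounded $H^\infty(\Sigma_\theta)$-calculus} if
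\begin{equation}\label{eq:calculus}
\|\varphi(A)\|\le K\sup_{\Sigma_\theta}|\varphi|,\qquad \varphi\in H_0^\infty(\Sigma_\theta).
\end{equation}
In other words, the sector is a $K$-spectral set. If $A$ has dense range, \eqref{eq:calculus} extends to all bounded holomorphic $\varphi$, \cite{CDMY96,Haa06}. This one bound controls imaginary powers, square functions and, when $\theta<\pi/2$ and $X$ is a UMD space, maximal regularity. We recall three ways in which it has been obtained from contractivity.

\subsection{Spectral sets in Hilbert space}
In a Hilbert space the numerical range is all one needs. For $\omega=\pi/2$, \eqref{eq:calculus} is von Neumann's inequality \cite{vN51}. Crouzeix and Delyon \cite{CD03} proved it for every sector, with $\theta=\omega$ and an absolute constant. General convex sets are treated in \cite{DD99,Cro07}, and \cite{PT26} reviews the present constants. All these arguments rest on the inner product.

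\subsection{Dilation and transference}
On a classical $L^p$-space, a \emph{positive} contraction semigroup dilates to a group of isometries \cite{Fen97}. Transference \cite{CW77} then gives \eqref{eq:calculus} for $\theta>\pi/2$, see \cite{Duo90,Haa06}. Xu \cite{Xu15} extended this to vector-valued $L^p$-spaces, for semigroups of the form $T_s\otimes I$ with $T_s$ contractively regular. Junge, Le Merdy and Xu \cite{JLX06} developed the theory on noncommutative $L^p$-spaces. They obtained \eqref{eq:calculus} for important classes of semigroups with dilations, and left the general case open.

\subsection{Convexity along the flow}
Carbonaro and Dragi\v{c}evi\'c \cite{CD17} proved \eqref{eq:calculus} by showing that an explicit convex function decreases along the semigroup. Their method gives optimal angles. It applies to symmetric semigroups that contract all classical $L^p$-norms at once.

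\smallskip\noindent
{\bf The question.} Outside Hilbert space, each of these results assumes more than contractivity for one norm. How much more is needed is among the open problems surveyed in \cite{Fac15}. We ask:
\begin{quote}
On which Banach spaces does the numerical range alone bound the $H^\infty$-calculus?
\end{quote}
We give a sufficient condition on the norm, which we call \emph{doubling}. Theorem \ref{thm:main} states that if $X$ or $X^*$ is doubling, then every $\omega$-accretive operator satisfies \eqref{eq:calculus} for every $\theta>\omega$. In section \ref{sec:examples} we verify the hypothesis for
\begin{itemize}
\item $L^p(\cM)$, where $\cM$ is any von Neumann algebra and $p\in\{2,4,6,\ldots\}\cup\{\frac43,\frac65,\ldots\}$;
\item $L^p(L^q)$ for all $1<p,q<\infty$, and iterated Lebesgue spaces with monotone exponents.
\end{itemize}
The classical $L^p$-spaces are included, but our main interest is in the noncommutative and mixed-norm cases. To our knowledge the conclusion is new even for the Schatten class $S^4$. We do not settle the problem for the other noncommutative exponents, see section \ref{sec:limits}.

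\section{Isomorphic geometry and dilations are not enough}

\subsection{Isomorphic geometry is not enough}
Let $(e_k)$ be a conditional basis of a Hilbert space, and set $Ae_k=2^ke_k$. This operator is sectorial of angle zero and has no bounded $H^\infty$-calculus, \cite{BC91}, \cite[Chapter 9]{Haa06}. Yet it is $\omega$-accretive for the equivalent norm
\[
|x|:=\sup\big\{\|e^{-zA}x\|\ :\ |\arg z|\le\pi/2-\omega\big\}.
\]
Thus conditions such as type, cotype or the UMD property cannot answer our question. The hypothesis has to involve the norm itself.

\subsection{Dilations are not enough}
Drury \cite{Dru11} found a contraction on the two-dimensional space $\ell^4_2$ that violates Matsaev's inequality. It therefore has no dilation to an invertible isometry of an $L^4$-space. On Schatten classes, even a completely positive contraction may have no isometric dilation \cite{JL07}.

What survives is differential information about the norm. Arhancet \cite{Arh26} recently used it to study contractive projections on noncommutative $L^p$-spaces, with particular attention to even $p$. He shows that such a projection is orthogonal for the Levi form of the norm at each point of its range. Lemma \ref{lem:energy} below is a quantitative statement in the same spirit, for an arbitrary contraction at an arbitrary point.

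\section{Doubling norms and the energy of a contraction}

\subsection{Doubling norms}
Fix $p>1$ and write
\[
F(x):=\|x\|^p,\qquad N_x(h):=F(x+h)+F(x-h)-2F(x).
\]
The function $N_x$ is continuous, nonnegative, even and convex, and $N_x(0)=0$.

\begin{definition}[{\bf Doubling norm}]
The space $X$ is \emph{$(p,M)$-doubling}, $M\ge1$, if
\begin{equation}\label{eq:doubling}
\int_I N_{x+tz}(h)\rd t\le M\int_{I'}N_{x+tz}(h)\rd t
\end{equation}
for all $x,z,h\in X$ and all adjacent intervals $I,I'\subset\R$ of equal length. It is \emph{doubling} if this holds for some $p$ and $M$.
\end{definition}

Throughout this section $X$ is $(p,M)$-doubling.\footnote{In sections 3 and 4, the constants implied by $\lesssim$ and $\approx$ depend only on $p$, $M$ and the angles involved. We write $\jp m:=1+|m|$.} The first lemma uses \eqref{eq:doubling} only for $z$ parallel to $h$. Estimates of this kind are familiar from convex functions with the engulfing property \cite{KM05} and from shifted $N$-functions \cite{DE08}.

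\begin{lemma}[{\bf Local geometry}]\label{lem:geometry}
The function $F$ has a real-linear G\^ateaux derivative $F'(x)$ at every point. Put $B_x(h):=F(x+h)-F(x)-F'(x)h\ge0$. There is $\delta=\delta(M)>0$ such that
\begin{align}
&B_x(h)\approx N_x(h)\approx N_{x+h}(h),\label{eq:g1}\\
&N_x(h+k)\lesssim N_x(h)+N_x(k),\qquad N_x(sh)\lesssim s^{1+\delta}N_x(h)\quad(0\le s\le1),\label{eq:g2}\\
&N_y(h)\lesssim N_x(h)+N_x(y-x),\label{eq:g3}\\
&N_x(z-x)\lesssim N_x(y-x)+N_y(z-y).\label{eq:g4}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu$ be the second derivative of the convex function $t\mapsto F(x+th)$, a positive measure. Then
\[
N_{x+th}(\eta h)=\int(\eta-|u-t|)_+\rd\mu(u).
\]
Insert this in \eqref{eq:doubling}, divide by $\eta^2$ and let $\eta\downarrow0$. We obtain $\mu(\operatorname{int}I)\le M\mu(\overline{I'})$. Shrinking $I$ around its center shows that $\mu$ has no atoms, and hence $\mu(I)\le M\mu(I')$. In particular $F$ is differentiable along every line. Its directional derivative is sublinear and odd, hence linear.

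For $s>0$ we have
\[
B_x(sh)=\int_0^s(s-u)\rd\mu(u)\approx s\mu([0,s]),\qquad B_x(-sh)\approx s\mu([-s,0])\approx s\mu([0,s]).
\]
Also $N_x(h)=B_x(h)+B_x(-h)$ and $N_{x+h}(h)\approx\mu([0,2])$. This gives \eqref{eq:g1} and $N_x(2h)\lesssim N_x(h)$. Convexity then gives the first part of \eqref{eq:g2}. The second part follows from $\mu([0,s/2])\le\frac M{M+1}\mu([0,s])$.

With $v=y-x$,
\[
N_y(h)=B_x(v+h)+B_x(v-h)-2B_x(v)\le N_x(v+h)+N_x(v-h),
\]
so \eqref{eq:g3} follows from \eqref{eq:g2}. Finally, $N_x(z-x)\lesssim N_x(y-x)+N_x(z-y)$. By \eqref{eq:g3} and \eqref{eq:g1}, the last term is $\lesssim N_y(z-y)+N_x(y-x)$.
\end{proof}

\subsection{The energy of a contraction}
For a linear contraction $S$ on $X$ we define
\begin{equation}\label{eq:energy}
D_S(x):=F'(x)(x-Sx)=F(x)-F(Sx)+B_x(Sx-x).
\end{equation}
It is affine in $S$, and $D_S(x)\ge B_x(Sx-x)\ge0$.

\begin{lemma}[{\bf Energy inequalities}]\label{lem:energy}
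For every contraction $S$ and all $x,y,h\in X$,
\begin{align}
|F'(x)(h-Sh)|&\le D_S(x)+N_x(h),\label{eq:e1}\\
N_x(Sh)&\lesssim D_S(x)+N_x(h),\label{eq:e2}\\
D_S(x)&\lesssim D_S(y)+N_x(y-x).\label{eq:e3}
\end{align}
\end{lemma}

\begin{proof}
Since $F(S(x+h))\le F(x+h)$,
\begin{equation}\label{eq:key}
0\le B_x(Sx-x+Sh)\le B_x(h)+D_S(x)+F'(x)(h-Sh).
\end{equation}
Applying this to $h$ and to $-h$ gives \eqref{eq:e1}. The right side of \eqref{eq:key} is then at most $2D_S(x)+2N_x(h)$. Since $N_x(Sx-x)\lesssim D_S(x)$, \eqref{eq:e2} follows from \eqref{eq:g1} and \eqref{eq:g2}.

For \eqref{eq:e3}, set $k=y-Sy$ and write
\[
D_S(x)=F'(x)(I-S)(x-y)+\big(F'(x)-F'(y)\big)k+D_S(y).
\]
By \eqref{eq:e1}, the first term is at most $\frac12D_S(x)+\frac12N_x(2(x-y))$. The second term equals
\[
B_x(y-x)+B_y(k)-B_x(y+k-x)\le N_x(y-x)+B_y(k),
\]
and $B_y(k)\approx B_y(-k)\le D_S(y)$.
\end{proof}

\subsection{The resolvent flow}
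From here to Proposition \ref{prop:bounded} we assume that
\begin{equation}\label{eq:standing}
A\ \text{is bounded, and }T_s=e^{-sA}\text{ satisfies }\|T_s\|\le e^{-\varepsilon s}\ \text{for some }\varepsilon>0 .
\end{equation}
No constant will depend on $\|A\|$ or $\varepsilon$. For $k\in\Z$ put
\[
R_k:=(I+2^kA)^{-1}=\int_0^\infty2^{-k}e^{-s/2^k}T_s\rd s,\qquad P_k:=\prod_{j<k}R_j,\qquad \Delta_k:=P_k-P_{k+1}.
\]
The $P_k$ are contractions. They converge in norm to $I$ as $k\to-\infty$ and to $0$ as $k\to\infty$. For $x\in X$ we write $x_k:=P_kx$, so that $x_{k+1}=R_kx_k$.

\begin{lemma}[{\bf Total energy of the flow}]\label{lem:flow}
There is $b=b(M)\ge0$ such that, for all $x\in X$ and $m\in\Z$,
\[
\sum_kN_{x_k}(x_{k+m}-x_k)+\sum_kD_{R_{k+m}}(x_k)\lesssim\jp m^bF(x).
\]
\end{lemma}

\begin{proof}
For every $y$ we have $F'(y)Ay=\lim_{s\downarrow0}s^{-1}D_{T_s}(y)\ge0$. Since $x_k-x_{k+1}=2^kAx_{k+1}$, it follows that
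\[
F(x_k)-F(x_{k+1})\ge B_{x_{k+1}}(x_k-x_{k+1}).
\]
By \eqref{eq:g1} and \eqref{eq:energy}, both $N_{x_k}(x_{k+1}-x_k)$ and $D_{R_k}(x_k)$ are $\lesssim F(x_k)-F(x_{k+1})$. Their sums over $k$ are therefore $\lesssim F(x)$.

Let $a_m:=\sum_kN_{x_k}(x_{k+m}-x_k)$. By \eqref{eq:g1} and \eqref{eq:g4}, $a_{-m}\approx a_m$ and $a_{m+n}\le C(a_m+a_n)$. Repeated halving gives $a_m\le(2C)^{\lceil\log_2m\rceil}a_1$ for $m\ge1$, which bounds the first sum. The second sum is then bounded by \eqref{eq:e3} with $y=x_{k+m}$.
\end{proof}

\section{Adapted square functions and the functional calculus}

Fix $\theta\in(\pi/2,\pi)$. Under \eqref{eq:standing} the spectrum of $A$ is a compact subset of $\Sigma_\theta$, so every holomorphic function on $\Sigma_\theta$ acts on $A$. We call such a function \emph{real} if it is real on $(0,\infty)$.

The plan is to attach to each $x\neq0$ a square function $Z_x$ for which the calculus is bounded. The doubling condition will then allow us to compare the square functions attached to different points of a line.

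\subsection{A sequence norm attached to a vector}
For $x\ne0$ and a sequence $\mathbf h=(h_k)_{k\in\Z}$ in $X$, set
\[
[\mathbf h]_x:=\inf\Big\{s>0\ :\ \sum_kN_{x_k}(h_k/s)\le F(x)\Big\}\in[0,\infty].
\]
This is a real seminorm, possibly infinite. By convexity and Fatou's lemma, it is subadditive over series that converge in each coordinate. It does not increase when the $h_k$ are multiplied by numbers in $[-1,1]$. Finally, if $\sum_kN_{x_k}(h_k)\le LF(x)$ with $L\ge1$, then $[\mathbf h]_x\le L$.

\begin{lemma}[{\bf Shifts and multipliers}]\label{lem:multipliers}
Let $x\neq0$.
\begin{enumerate}
\item[(i)] For $m\in\Z$ we have $[(h_{k+m})_k]_x\lesssim\jp m^b[\mathbf h]_x$.
\item[(ii)] Let $S_k$ be contractions with $\sum_kD_{S_k}(x_k)\le LF(x)$, where $L\ge1$. Then
\[
[(S_kh_k)_k]_x\lesssim L[\mathbf h]_x,\qquad \sum_k|F'(x_k)(h_k-S_kh_k)|\lesssim L\,F(x)[\mathbf h]_x .
\]
\item[(iii)] Let $u_k$ be real holomorphic functions on $\Sigma_\theta$ with $|u_k(z)|\le\chi(2^k|z|)^{1/2}$. Then $[(u_k(A)h_k)_k]_x\lesssim[\mathbf h]_x$.
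\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may assume $\sum_kN_{x_k}(h_k)\le F(x)$. By \eqref{eq:g3},
\[
N_{x_k}(h_{k+m})\lesssim N_{x_{k+m}}(h_{k+m})+N_{x_{k+m}}(x_k-x_{k+m}),
\]
so (i) follows from Lemma \ref{lem:flow}. Summing \eqref{eq:e2} and \eqref{eq:e1} over $k$ gives (ii).

For (iii), Lemma \ref{lem:laplace} gives $u_k(A)=\int_0^\infty\kappa_k(s)T_s\rd s$, where $\kappa_k$ is real and $|\kappa_k(s)|\lesssim s^{-1}\chi(2^{-k}s)^{1/2}$. Restrict $\kappa_k$ to $[2^{k+m-1},2^{k+m})$ and split it into positive and negative parts. We obtain
\[
u_k(A)=C\sum_m2^{-|m|/2}\big(U^+_{k,m}-U^-_{k,m}\big),\qquad U^\pm_{k,m}=\int_0^\infty\kappa^\pm_{k,m}(s)T_s\rd s,
\]
where
\[
0\le\kappa^\pm_{k,m}(s)\le2^{-k-m}e^{-s/2^{k+m}}.
\]
Let $c^\pm_{k,m}:=1-\int\kappa^\pm_{k,m}\in[0,1]$. The operator $S^\pm_{k,m}:=U^\pm_{k,m}+c^\pm_{k,m}I$ is an average of contractions. Since $D_{T_s}\ge0$ and $D_I=0$,
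\[
D_{S^\pm_{k,m}}(x_k)=\int_0^\infty\kappa^\pm_{k,m}(s)D_{T_s}(x_k)\rd s\le D_{R_{k+m}}(x_k).
\]
By (ii) and Lemma \ref{lem:flow}, $[(U^\pm_{k,m}h_k)_k]_x\lesssim\jp m^b$. Summation over $m$ proves (iii).
\end{proof}

\subsection{The adapted square function}
For $x\ne0$ and $f\in X$, define
\[
Z_x(f):=[(\Delta_kf)_k]_x .
\]
Part (i) below adapts the usual change-of-function argument for square functions, as in \cite{CDMY96}.

\begin{proposition}[{\bf Calculus for the adapted square function}]\label{prop:square}
Let $x\neq0$.
\begin{enumerate}
\item[(i)] If $\psi$ is real and holomorphic on $\Sigma_\theta$ with $|\psi|\le2$, then $Z_x(\psi(A)f)\lesssim Z_x(f)$.
\item[(ii)] $Z_x(x)\approx1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:reproducing} provides real functions $d,w$ with $|d(z)|+|w(z)|\lesssim\chi(|z|)$ such that
\begin{equation}\label{eq:reproducing}
\Delta_k=d(2^kA),\qquad I=\sum_j(I-R_j)\,w(2^jA)\,\Delta_j .
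\end{equation}
The product $\chi(r)\chi(2^mr)$ is at most $2^{-|m|}$ and at most $\chi(r)$. Hence
\begin{equation}\label{eq:overlap}
|d(2^kz)\,w(2^{k+m}z)|\lesssim2^{-|m|/2}\chi(2^k|z|)^{1/2}.
\end{equation}

By \eqref{eq:reproducing}, $\Delta_k\psi(A)f=\sum_mu_{k,m}(A)\Delta_{k+m}f$, where
\[
u_{k,m}(z)=\psi(z)\,\frac{2^{k+m}z}{1+2^{k+m}z}\,d(2^kz)\,w(2^{k+m}z).
\]
These functions also obey the bound \eqref{eq:overlap}. Parts (i) and (iii) of Lemma \ref{lem:multipliers} give
\[
Z_x(\psi(A)f)\lesssim\sum_m2^{-|m|/2}\jp m^bZ_x(f)\lesssim Z_x(f).
\]

The upper bound in (ii) is Lemma \ref{lem:flow} with $m=1$. For the lower bound, put
\[
h_k^{(m)}:=d(2^kA)\,w(2^{k+m}A)\,\Delta_{k+m}x .
\]
As above, $[\mathbf h^{(m)}]_x\lesssim2^{-|m|/2}\jp m^bZ_x(x)$. By convexity and \eqref{eq:reproducing},
\[
F(x_k)-F(x_{k+1})\le F'(x_k)\Delta_kx=\sum_mF'(x_k)(I-R_{k+m})h_k^{(m)} .
\]
Sum over $k$, and apply Lemma \ref{lem:multipliers}(ii) with $S_k=R_{k+m}$ together with Lemma \ref{lem:flow}. This yields
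\[
F(x)\lesssim\sum_m\jp m^bF(x)[\mathbf h^{(m)}]_x\lesssim F(x)Z_x(x).\qedhere
\]
\end{proof}

\subsection{The calculus in the original norm}
The next proof is the only place where \eqref{eq:doubling} is used with independent $z$ and $h$. It compares $g=\varphi(A)f$ with $f$ through convex functions of the pair $(f,g)$, an idea that goes back to Burkholder's work on martingale transforms \cite{Bur84}.

\begin{proposition}[{\bf Bounded generators}]\label{prop:bounded}
Let $X$ be $(p,M)$-doubling and let $A$ satisfy \eqref{eq:standing}. Then $\|\varphi(A)\|\lesssim\sup_{\Sigma_\theta}|\varphi|$ for every bounded holomorphic $\varphi$ on $\Sigma_\theta$.
\end{proposition}

\begin{proof}
We can write $\varphi=\varphi_1+i\varphi_2$ with $\varphi_1,\varphi_2$ real and bounded by $\sup|\varphi|$. So we may assume that $\varphi$ is real and $|\varphi|\le1$. Fix $f\ne0$ and set
\[
g:=\varphi(A)f,\qquad x(t):=g+tf,\qquad \Lambda(t):=\sum_kN_{P_kg+tP_kf}(\Delta_kf).
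\]

Let $|t|\le1$ and $x=x(t)\neq0$. Then $x=\psi(A)f$ with $\psi=\varphi+t$. Proposition \ref{prop:square} gives $1\lesssim Z_x(x)\lesssim Z_x(f)$. By the definition of $Z_x$ and the bound $N_y(2h)\lesssim N_y(h)$,
\begin{equation}\label{eq:small-t}
F(x(t))\lesssim\Lambda(t),\qquad |t|\le1 .
\end{equation}
This also holds trivially if $x(t)=0$.

Now let $t\ge2$ and $x=x(t)$. Then $tf=\psi(A)x$ with $\psi=t/(\varphi+t)$ and $|\psi|\le2$. In particular $x\neq0$. Proposition \ref{prop:square} gives $Z_x(tf)\lesssim1$, that is,
\[
\sum_kN_{x_k}(t\Delta_kf/C_0)\le F(x)
\]
for a constant $C_0\ge2$. By the second part of \eqref{eq:g2},
\begin{equation}\label{eq:large-t}
\Lambda(t)\lesssim t^{-1-\delta}F(x(t)),\qquad t\ge C_0 .
\end{equation}

Each term of $\Lambda$ has the form appearing in \eqref{eq:doubling}. Hence, for $R\ge C_0$,
\[
\int_{-1}^1\Lambda(t)\rd t\le\int_{-R}^R\Lambda(t)\rd t\le M\int_R^{3R}\Lambda(t)\rd t .
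\]
By convexity, $F(g)\le\frac12\int_{-1}^1F(x(t))\rd t$. Combining this with \eqref{eq:small-t} and \eqref{eq:large-t}, we find
\[
\|g\|^p\le C_1R^{-\delta}\big(\|g\|+3R\|f\|\big)^p .
\]
Choose $R\ge C_0$ so large that $C_1R^{-\delta}\le2^{-p}$. Then $\|g\|\le3R\|f\|$.
\end{proof}

\begin{theorem}[{\bf The numerical range bounds the calculus}]\label{thm:main}
Suppose that $X$ or $X^*$ is $(p,M)$-doubling, and let $0<\omega\le\pi/2$ and $\omega<\theta<\pi$. There is $K=K(p,M,\omega,\theta)$ such that every $\omega$-accretive operator $A$ on $X$ satisfies
\[
\|\varphi(A)\|\le K\sup_{\Sigma_\theta}|\varphi|,\qquad\varphi\in H_0^\infty(\Sigma_\theta).
\]
In particular, the negative generator of every contraction $C_0$-semigroup on $X$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta>\pi/2$.
\end{theorem}

\begin{proof}
First let $\omega=\pi/2$. The shifted Yosida approximations
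\[
A_\varepsilon:=\varepsilon I+\varepsilon^{-1}\big(I-(I+\varepsilon A)^{-1}\big)
\]
satisfy \eqref{eq:standing}, and so do their adjoints. Proposition \ref{prop:bounded}, applied to $A_\varepsilon$ or to $A_\varepsilon^*$, bounds $\varphi(A_\varepsilon)$ uniformly in $\varepsilon$. For $\Real w<0$, the resolvents $(w-A_\varepsilon)^{-1}$ converge strongly to $(w-A)^{-1}$ and are bounded by $1/|\Real w|$. By dominated convergence in \eqref{eq:cauchy}, $\varphi(A_\varepsilon)\to\varphi(A)$ strongly.

Now let $\omega<\pi/2$ and $\beta=\pi/2-\omega$. Lemma \ref{lem:splitting} and a deformation of the contour in \eqref{eq:cauchy} give
\[
\varphi(A)=\varphi_+(e^{i\beta}A)+\varphi_-(e^{-i\beta}A),
\]
where $\varphi_\pm\in H_0^\infty(\Sigma_{\pi/2+\eta})$ and $\sup|\varphi_\pm|\lesssim\sup|\varphi|$. The first case applies to both operators $e^{\pm i\beta}A$.
\end{proof}

\section{Noncommutative and mixed-norm spaces}\label{sec:examples}

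The doubling condition passes to closed subspaces. So if $X^*$ is doubling, Theorem \ref{thm:main} applies to all quotients of $X$ as well.

\subsection{Even exponents}
Let $L^p(\cM)$ be the noncommutative $L^p$-space of an arbitrary von Neumann algebra, with its tracial functional $\operatorname{tr}$, see \cite{PX03}.

\begin{proposition}[{\bf Polynomial norms}]\label{prop:polynomial}
If $\|\cdot\|^{2n}$ is a real polynomial on $X$, then $X$ is $(2n,M)$-doubling with $M$ depending only on $n$.
\end{proposition}

\begin{proof}
The function $t\mapsto N_{x+tz}(h)$ is a nonnegative polynomial of degree at most $2n$. On the space of polynomials of degree at most $2n$, the norms of $L^1(0,1)$ and $L^1(-1,0)$ are equivalent. An affine change of variable gives \eqref{eq:doubling}.
\end{proof}

On $L^{2n}(\cM)$ we have $\|x\|^{2n}=\operatorname{tr}((x^*x)^n)$. This space is also the dual of $L^{2n/(2n-1)}(\cM)$. Theorem \ref{thm:main} now gives the following.

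\begin{corollary}[{\bf Noncommutative $L^p$-spaces}]\label{cor:nc}
Let $X$ be a closed subspace of $L^{2n}(\cM)$ or a quotient of $L^{2n/(2n-1)}(\cM)$. Every $\omega$-accretive operator on $X$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta>\omega$. The constant depends only on $n$, $\omega$ and $\theta$.
\end{corollary}

\subsection{Mixed norms}
In this subsection we display the exponent and write $N^{(p)}_x(h)$. The implied constants may depend on all the exponents involved.

\begin{proposition}[{\bf Change of exponent}]\label{prop:exponent}
A Hilbert space is $(q,M_q)$-doubling for every $q>1$. If $X$ is $(p,M)$-doubling and $r\ge p$, then $X$ and $L^r(\Omega;X)$ are $(r,M')$-doubling with $M'=M'(p,r,M)$.
\end{proposition}

\begin{proof}
Let $a$ and $c$ be half the sum and half the difference of $\|x+h\|$ and $\|x-h\|$. Then $|c|\le a$ and $\max\{\|x\|,\|h\|\}\le a\le\|x\|+\|h\|$. For every $p>1$,
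\begin{align*}
N^{(p)}_x(h)&=\big((a+c)^p+(a-c)^p-2a^p\big)+2\big(a^p-\|x\|^p\big)\\
&\approx a^{p-2}\big(c^2+a(a-\|x\|)\big).
\end{align*}
Consequently, in any Banach space and for any $p,r>1$,
\begin{equation}\label{eq:exponent}
N^{(r)}_{x+tz}(h)\approx v(t)^{r-p}N^{(p)}_{x+tz}(h),\qquad v(t):=\|x+tz\|+\|h\| .
\end{equation}
We may assume $z,h\ne0$. If $t_0$ minimizes $v$, then $\|z\||t-t_0|\le2v(t)$. Hence $v(t)\approx v(t_0)+\|z\||t-t_0|$.

In a Hilbert space $N_x^{(2)}(h)=2\|h\|^2$. Since $q-2>-1$,
\[
\int_Iv^{q-2}\rd t\approx|I|\,\Big(v(t_0)+\|z\|\big(|I|+\operatorname{dist}(t_0,I)\big)\Big)^{q-2}.
\]
These quantities are comparable for adjacent intervals of equal length, which proves the first claim.

For the second claim, let $I,I'$ be adjacent and of length $\ell$. One of the two outer thirds of $I'$, call it $I''$, lies at distance at least $\ell/6$ from $t_0$. For $t\in I$ and $t''\in I''$,
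\[
v(t)\le v(t'')+2\ell\|z\|\le25\,v(t'').
\]
Applying \eqref{eq:doubling} to consecutive intervals of length $\ell/3$ gives $\int_IN^{(p)}_{x+tz}(h)\rd t\lesssim\int_{I''}N^{(p)}_{x+tz}(h)\rd t$. As $r\ge p$, \eqref{eq:exponent} now shows that $X$ is $(r,M')$-doubling. Integration over $\Omega$ gives the same for $L^r(\Omega;X)$.
\end{proof}

Starting from $\C$ and iterating, we see that $L^{p_1}(L^{p_2}(\cdots L^{p_n}))$ is doubling when $p_1\ge\cdots\ge p_n>1$. Passing to the dual reverses the order of the exponents.

\begin{corollary}[{\bf Mixed-norm spaces}]\label{cor:mixed}
The conclusion of Theorem \ref{thm:main} holds on the following spaces, over $\sigma$-finite measures:
\begin{enumerate}
\item[(i)] $L^p(L^q)$, for all $1<p,q<\infty$;
\item[(ii)] $L^{p_1}(L^{p_2}(\cdots L^{p_n}))$, for every monotone sequence of exponents in $(1,\infty)$;
\item[(iii)] $L^r(\Omega;L^{2n}(\cM))$ for $2n\le r<\infty$, and its dual.
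\end{enumerate}
\end{corollary}

The semigroup may act on all variables jointly, and need be neither positive nor regular.

\subsection{Unconditionality and maximal regularity}

\begin{corollary}[{\bf Contractive projections}]\label{cor:projections}
Suppose that $X$ or $X^*$ is $(p,M)$-doubling. Let $E_0=0,E_1,\ldots,E_n$ be contractive projections on $X$ with $E_iE_j=E_{\min\{i,j\}}$. Then
\[
\Big\|\sum_{k=1}^n\epsilon_k(E_k-E_{k-1})\Big\|\le C(p,M)\qquad\text{for all }|\epsilon_k|\le1 .
\]
\end{corollary}

\begin{proof}
The operator $A=I+\sum_{j=1}^n2^j(I-E_j)$ satisfies \eqref{eq:standing}. It equals $2^k-1$ on the range of $E_k-E_{k-1}$, and $2^{n+1}-1$ on $\ker E_n$. By Carleson's theorem \cite[Chapter VII]{Gar81}, the lacunary sequence $(2^k-1)_{k\ge1}$ is interpolating for $H^\infty(\Sigma_{3\pi/4})$. Hence the sum equals $\varphi(A)$ for some $\varphi$ bounded by an absolute constant. Apply Proposition \ref{prop:bounded} to $A$ or $A^*$.
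\end{proof}

For conditional expectations on $L^p(\Omega;X)$, the corollary says that a doubling space is a UMD space. So is any space whose dual is doubling.

\begin{corollary}[{\bf Maximal regularity}]
Suppose that $X$ or $X^*$ is doubling, and that $A$ is $\omega$-accretive with $\omega<\pi/2$. Let $1<r<\infty$ and $T<\infty$. For every $f\in L^r(0,T;X)$, the solution of $u'+Au=f$, $u(0)=0$, satisfies $u',Au\in L^r(0,T;X)$.
\end{corollary}

\begin{proof}
The operator $I+A$ is invertible and $\omega$-accretive. Theorem \ref{thm:main} gives $\|(I+A)^{is}\|\le Ke^{\theta|s|}$ for some $\theta<\pi/2$. On a UMD space, this bound implies maximal regularity for $I+A$ by the Dore--Venni theorem \cite{DV87}. On a bounded interval the shift by $I$ is immaterial.
\end{proof}

\subsection{The remaining exponents}\label{sec:limits}
The doubling condition cannot be expected for all Schatten classes. In $S^p$ with $p>2$, take the matrix units $x=e_{11}$, $z=e_{12}$ and $h=\eta e_{21}$. A computation of singular values gives, locally uniformly in $t$,
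\[
N^{(p)}_{x+tz}(h)=p\,\eta^2(1+t^2)^{p/2-2}+o(\eta^2),\qquad\eta\to0 .
\]
For $2<p<3$ this weight is integrable on $\R$, so \eqref{eq:doubling} fails. Adding a large multiple of $e_{33}$ to $x$ and using \eqref{eq:exponent}, one sees that no other power of the norm does better. This limits the method, but it gives no counterexample to \eqref{eq:calculus}. We do not know whether every contraction semigroup on $L^p(\cM)$ has a bounded $H^\infty$-calculus when neither $p$ nor its conjugate is an even integer.

\appendix
\section{Three facts about holomorphic functions on a sector}

These facts are of a standard type, and we prove them in the form used above. In the first two, $\pi/2<\theta<\pi$ and $A$ satisfies \eqref{eq:standing}.

\begin{lemma}[{\bf Laplace representation}]\label{lem:laplace}
Let $u$ be real and holomorphic on $\Sigma_\theta$ with $|u(z)|\le\chi(2^k|z|)^{1/2}$. Then $u(A)=\int_0^\infty\kappa(s)T_s\rd s$, where $\kappa$ is real and $|\kappa(s)|\lesssim s^{-1}\chi(2^{-k}s)^{1/2}$.
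\end{lemma}

\begin{proof}
Take $\pi/2<\nu<\theta$ in \eqref{eq:cauchy} and insert $(w-A)^{-1}=-\int_0^\infty e^{sw}T_s\rd s$. This gives the formula with
\[
\kappa(s)=-\frac1{2\pi i}\int_{\partial\Sigma_\nu}u(w)e^{sw}\rd w,
\]
which is real by symmetry. Bound $|u(w)|$ in turn by $(2^k|w|)^{1/2}$ and by $(2^k|w|)^{-1/2}$. Integrating against $e^{-s|w||\cos\nu|}$ gives $|\kappa(s)|\lesssim\min\{2^{k/2}s^{-3/2},\,2^{-k/2}s^{-1/2}\}$.
\end{proof}

\begin{lemma}[{\bf Reproducing formula}]\label{lem:reproducing}
There are real holomorphic functions $d,w$ on $\Sigma_\theta$ with $|d(z)|+|w(z)|\lesssim\chi(|z|)$ for which \eqref{eq:reproducing} holds, with convergence in norm.
\end{lemma}

\begin{proof}
Let $\Pi(z):=\prod_{j<0}(1+2^jz)^{-1}$, so that $P_k=\Pi(2^kA)$. On $\Sigma_\theta$, the $j$-th factor has modulus at most $1$ if $2^j|z|\ge2$, and at most $1+2^{j+1}|z|$ if $2^j|z|\le\frac12$. There are at most two other factors, each bounded by $1/\sin\theta$. Hence all subproducts are uniformly bounded. Keeping one factor aside, we get $|\Pi(z)|\lesssim(1+|z|)^{-1}$. Since $\Pi$ is holomorphic in $|z|<2$ and $\Pi(0)=1$, we also have $|1-\Pi(z)|\lesssim|z|$. Thus $d(z):=\Pi(z)-\Pi(2z)$ is $O(\chi(|z|))$.

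Let $Q(y):=30\int_0^yu^2(1-u)^2\rd u$, so that $Q(0)=0$ and $Q(1)=1$. Put
\[
w(z):=\frac{1+z}z\int_0^1Q'\big(\Pi(2z)+\tau d(z)\big)\rd\tau .
\]
The integral is $O(\chi(|z|)^2)$, so $w(z)=O(\chi(|z|))$. By construction,
\[
(I-R_j)\,w(2^jA)\,\Delta_j=Q(P_j)-Q(P_{j+1}),
\]
and the sum over $j$ telescopes to $Q(I)-Q(0)=I$.
\end{proof}

\begin{lemma}[{\bf Splitting a sector}]\label{lem:splitting}
Let $0<\omega<\pi/2$, $\omega<\theta<\pi$ and $\beta=\pi/2-\omega$. There is $\eta>0$ such that every $\varphi\in H_0^\infty(\Sigma_\theta)$ can be written on $\Sigma_{\omega+\eta}$ as
\[
\varphi(z)=\varphi_+(e^{i\beta}z)+\varphi_-(e^{-i\beta}z),
\]
with $\varphi_\pm\in H_0^\infty(\Sigma_{\pi/2+\eta})$ and $\sup|\varphi_\pm|\lesssim\sup|\varphi|$.
\end{lemma}

\begin{proof}
Choose $\omega<\nu<\min\{\theta,\pi/2\}$ and put $\eta=(\nu-\omega)/2$. For $z\in\Sigma_\nu$,
\[
\varphi(z)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\varphi(w)\Big(\frac zw\Big)^{1/2}\frac{\mathrm{d}w}{w-z}.
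\]
The contribution of the ray $\arg w=\nu$ continues holomorphically to $\nu-2\pi<\arg z<\nu$. On the smaller sector $\omega-\pi-\eta<\arg z<\omega+\eta$ we have $|w-z|\gtrsim|w|+|z|$. There the contribution is bounded by a constant times
\[
\int_0^\infty|\varphi(re^{i\nu})|\Big(\frac{|z|}r\Big)^{1/2}\frac{\mathrm{d}r}{r+|z|}.
\]
This is $\lesssim\sup|\varphi|$. It is also $O(\chi(|z|)^a)$ whenever $\varphi$ is, for $0<a<\frac12$. Rotation by $e^{i\beta}$ maps the smaller sector onto $\Sigma_{\pi/2+\eta}$ and defines $\varphi_+$. The other ray gives $\varphi_-$ in the same way.
\end{proof}

\end{document}
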